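\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\renewcommand\labelenumi{\rm(\roman{enumi})}
\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{slemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{sremark}[equation]{Remark}
\newtheorem{sexample}[equation]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\OOO}{\mathscr O}
\newcommand{\YYY}{\mathscr Y}
\newcommand{\CCC}{\mathscr C}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Elliptic fibrations and singular Fano varieties]{Non-rationality of elliptic fibrations\\ and of singular Fano varieties}
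\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Sarkisov's non-rationality theorem for elliptic fibrations with a section. It holds in every dimension and allows arbitrary singularities. As an application, we obtain terminal Fano $n$-folds of any index from $2$ to $n/2$ that are not birational to conic bundles and have only biregular birational self-maps.
\end{abstract}
\maketitle

\section{Introduction}
Prokhorov \cite{P1} studies the rationality of singular Fano threefolds by transforming them into other Mori fiber spaces. When the result is a conic bundle, the singularities cause no further difficulty, because the answer can be read on the base. A standard conic bundle over a rational surface $S$ with discriminant $\Delta$ is not rational if $|4K_S+\Delta|\ne\varnothing$ \cite{Sar}, and even if $|2K_S+\Delta|\ne\varnothing$ \cite{CKPZ}. For varieties with no conic bundle structure one usually applies the Noether--Fano method, which treats each type of singular point separately and becomes much harder as the index grows.

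We give a criterion of Sarkisov's kind for fibrations into elliptic curves. Let $\KK$ be the function field of a complex variety of positive dimension, let $E$ be an elliptic curve over $\KK$, and let $Y$ be a projective variety with function field $\KK(E)$. On each smooth projective model $S$ of $\KK$ the curve $E$ defines three objects (see \ref{ss:ell} and \ref{ss:height}):
\begin{itemize}
\item the fundamental divisor class $L_S$ of the minimal Weierstrass equation;
\item an explicit effective $\QQ$-divisor $\Gamma_S$, supported where the fibers are reducible;
\item the height pairing $\langle\,\cdot\,,\cdot\,\rangle_S$ on $E(\KK)$, with values in $\Pic(S)_\QQ$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $P_1,\dots,P_m\in E(\KK)$ span $E(\KK)\otimes\QQ$, where $m\ge0$. Suppose that the divisor
\[
D_S:=K_S+2L_S-\Gamma_S-\tfrac14\textstyle\sum_j\langle P_j,P_j\rangle_S
\]
is pseudo-effective on every smooth projective model $S$. Then every dominant rational map $Y\dashrightarrow Z$ with uniruled general fiber factors through the elliptic fibration $Y\dashrightarrow S$. In particular, $Y$ is not birational to a conic bundle and is not rational.
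\end{theorem}

The canonical class of a Weierstrass model is the pull-back of $K_S+L_S$, so the hypothesis leaves room for rationally connected varieties. It can often be checked on a single model, and the coefficient $2$ is optimal.

\begin{theorem}\label{thm:W}
Let $L$ be a divisor on a smooth projective variety $S$. Consider Weierstrass fibrations $W\to S$ given by
\[
y^2=x^3+Ax+B,\qquad A\in H^0(S,4L),\quad B\in H^0(S,6L),
\]
that satisfy the following condition:
\begin{itemize}
\item[$(*)$] the singular locus of $W$ has codimension at least $3$, the discriminant $\{4A^3+27B^2=0\}$ has multiplicity at most $4$ at every point, and the Mordell--Weil group is finite.
\end{itemize}
\begin{enumerate}
\item If $K_S+2L$ is pseudo-effective, then the conclusion of Theorem~\ref{thm:main} holds for every such $W$.
\item If $K_S+2L$ is not pseudo-effective, $L$ is very ample and $\dim S\ge2$, then some such $W$ has a pencil of uniruled divisors that does not come from $S$.
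\end{enumerate}
\end{theorem}

Our main application is to Fano varieties of large index.

\begin{theorem}\label{thm:Fano}
Let $2\le r\le n/2$ and $a=n-r$. Let $X\subset\PP(1^n,2a,3a)$ be a hypersurface of degree $6a$ of the form
\[
y^2=x^3+A(t_1,\dots,t_n)\,x+B(t_1,\dots,t_n),
\]
smooth outside the point $o=\{t_1=\dots=t_n=0\}\cap X$. Then $X$ is an $n$-dimensional Fano variety with terminal singularities, $\Cl(X)=\ZZ\cdot H$ and $-K_X=rH$. It is Gorenstein if $n=2r$. Moreover:
\begin{enumerate}
\item every dominant rational map $X\dashrightarrow Z$ with uniruled general fiber factors through the projection $X\dashrightarrow\PP^{n-1}$, so $X$ is not birational to a conic bundle;
\item every birational map between two such varieties is an isomorphism, so $\operatorname{Bir}(X)=\operatorname{Aut}(X)$.
\end{enumerate}
\end{theorem}

No generality is assumed here, and further singular points are allowed (Remark~\ref{rem:sing}). In dimension three we obtain the following, with no bound on the number of singular points.

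\begin{corollary}\label{cor:3}
Let $W\to S$ be a Weierstrass threefold over a smooth projective surface. Suppose that its Mordell--Weil group is finite and its singularities are isolated of types $\mathrm{cA}_1$, $\mathrm{cA}_2$ or $\mathrm{cA}_3$. If $W$ is rational, then $L$ is the pull-back of $\OOO(1)$ under a birational morphism $S\to\PP^2$, so $W$ is birational to a sextic in $\PP(1,1,1,2,3)$.
\end{corollary}

The excluded sextics are double Veronese cones; see \cite{Gr2} and \cite{PV} for the smooth and the singular case.

The closest earlier results concern pencils of del Pezzo surfaces of degree $1$. These were treated by Pukhlikov \cite{Pu1} and Grinenko \cite{Gr1} for smooth threefolds, and in \cite{KOPP} for threefolds with $\mathrm{cA}_1$ points. Pukhlikov \cite{Pu2} described the rationally connected fibrations and birational self-maps of general Fano hypersurfaces of index two and large dimension. In larger index, Koll\'ar \cite{Ko95} proved non-ruledness for very general hypersurfaces, and Chen and Stapleton \cite{CS} found Fano varieties with finitely many birational self-maps in positive characteristic.

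Our proof borrows three ideas. Multiplicities are bounded by intersecting with elliptic curves, as in Manin's treatment of del Pezzo surfaces of degree $1$ \cite{Ma}. The base is replaced by a higher model, as in \cite{Sar}. Reducible fibers are handled as in Shioda's theory of heights \cite{Sh}.

The criterion does not settle the rationality of singular quartic threefolds or sextic double solids, which lie outside the range $\mathrm g(X)\ge5$ of \cite{P1}. For instance, the projection of a general sextic double solid with a $\mathrm{cA}_2$ point from that point gives $\deg D_{\PP^2}=-1/2$.

\section{Preliminaries}
\subsection{Set-up}
We work over $\CC$. A \emph{covering family of rational curves} on $Y$ is a dominant rational map $\CCC=T\times\PP^1\dashrightarrow Y$ that is non-constant on a general fiber $C=\{\tau\}\times\PP^1$. We shrink the smooth variety $T$ freely. Thus $\CCC$ maps regularly to any given projective model of $Y$ or of $\KK$, and intersection numbers with $C$ are degrees of pull-backs.

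Any given effective divisor has non-negative degree on a general $C$, hence so does any pseudo-effective class. On a smooth projective model $\tilde Y$ a general $C$ is free, so
\begin{equation}\label{eq:free}
K_{\tilde Y}\cdot C\le-2
\end{equation}
(see \cite[II.3]{KoRC}). If the general fiber of $Y\dashrightarrow Z$ is uniruled, then this map contracts a covering family of rational curves. A smooth projective variety is uniruled if and only if its canonical class is not pseudo-effective \cite{BDPP}.

A smooth projective model $S$ of $\KK$ is \emph{adapted} to $\CCC$ if, for every closed subset of $S$ of codimension at least $2$, the image of a general $C$ avoids that subset.

\begin{slemma}\label{lem:adapted}
Every covering family has an adapted model.
\end{slemma}
\begin{proof}
Start with any smooth projective model $S_0$ and the morphism $\CCC\to S_0$. A prime divisor $R\subset\CCC$ whose image has codimension at least $2$ lies in the proper closed subset where the fiber dimension jumps. So there are finitely many such $R$.

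The restriction of $\ord_R$ to $\KK$ is a non-trivial discrete valuation. Its residue field has transcendence degree at least
\[
\dim R-(\dim\CCC-\dim S_0)=\dim S_0-1,
\]
so it is divisorial \cite[Lemma 2.45]{KM}. Choose a smooth projective $S\to S_0$ on which all these valuations have divisorial centers, and shrink $T$ so that $\CCC\to S$ is a morphism.

Now no prime divisor of $\CCC$ is mapped into codimension $2$. Hence the preimage of a closed subset of codimension at least $2$ has dimension less than $\dim T$, and it misses a general $C$.
\end{proof}

\subsection{Singularities}
We need only the following standard fact.

\begin{slemma}[{\cite[3.14]{Ko97}}]\label{lem:can}
Let $V$ be a smooth variety and let $G$ be an effective $\QQ$-divisor with $\mult_vG\le1$ for all $v\in V$. Then $(V,G)$ is canonical. That is, for every projective birational morphism $\mu:\tilde V\to V$ with $\tilde V$ smooth, the divisor $K_{\tilde V}+\mu_*^{-1}G-\mu^*(K_V+G)$ is effective.
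\end{slemma}

\subsection{Elliptic fibrations}\label{ss:ell}
Let $S$ be a smooth projective model of $\KK$. The curve $E$ has an equation $y^2=x^3+Ax+B$ with $A\in H^0(4L_S)$ and $B\in H^0(6L_S)$ which is \emph{minimal}: no prime divisor $F$ has $\ord_FA\ge4$ and $\ord_FB\ge6$. These data are unique up to isomorphism.

Take the minimal regular model over each point of codimension one \cite[Ch.~IV]{Si}. We obtain an open subset $S^\circ\subset S$ with complement of codimension at least $2$, and a flat projective morphism $\pi:\YYY\to S^\circ$ with $\YYY$ smooth and generic fiber $E$. We may remove further closed subsets of codimension at least $2$ from $S^\circ$. This does not change $\Pic(S^\circ)=\Pic(S)$. In this way any finite set of points $Q\in E(\KK)$ gives sections $\sigma_Q$, and
\begin{equation}\label{eq:K}
K_\YYY=\pi^*(K_S+L_S),\qquad \sigma_Q^*\OOO_\YYY(\sigma_Q)=\OOO(-L_S).
\end{equation}

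Let $F\subset S$ be a prime divisor. Write the geometric fiber over its generic point as $\sum_{i=0}^sm_i\Theta_i$, where $\Theta_0$ is any component of multiplicity $1$. The matrix $(-\Theta_i\cdot\Theta_j)_{i,j\ge1}$ is a Cartan matrix of type $\mathrm A$, $\mathrm D$ or $\mathrm E$. Let $(c_{ij})$ be its inverse and put
\[
\gamma(F):=\max_{i\ge1}\ c_{ii}/m_i^2,\qquad \Gamma_S:=\sum_F\gamma(F)\,F,
\]
with $\gamma(F)=0$ if $s=0$. The number $\gamma(F)$ is the squared covering radius of the root lattice \cite[Ch.~4 and 21]{CSl}. The table lists it together with the order $d(F)$ of the minimal discriminant.
\[
\renewcommand\arraystretch{1.3}
\begin{array}{c|cccccccc}
\text{type}&\mathrm I_n\ (n\ge1)&\mathrm{II}&\mathrm{III}&\mathrm{IV}&\mathrm I_n^*&\mathrm{IV}^*&\mathrm{III}^*&\mathrm{II}^*\\\hline
d&n&2&3&4&n+6&8&9&10\\
\gamma&\lfloor n^2/4\rfloor/n&0&\frac12&\frac23&1+\frac n4&\frac43&\frac32&1
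\end{array}
\]
In particular,
\begin{equation}\label{eq:gamma}
\gamma(F)\le d(F)/4.
\end{equation}

A $\QQ$-divisor on $\YYY$ is called \emph{flat} if it has degree $0$ on every component of the fibers over points of codimension one. By Zariski's lemma, a flat class that is trivial in $\Pic(E)_\QQ$ is a pull-back from $S$.

\begin{slemma}\label{lem:V}
Let $M$ be an effective divisor on $\YYY$ with no vertical components, of degree $k>0$ on the fibers, and let $Q\in E(\KK)$. Then there is a vertical $\QQ$-divisor $V_Q$ such that
\[
\tfrac1kM-\sigma_Q+V_Q\ \text{ is flat},\qquad\sigma_Q^*V_Q=0,\qquad V_Q\le\pi^*\Gamma_S.
\]
\end{slemma}
\begin{proof}
Work over one prime divisor $F$ and let $\Theta_0$ be the component met by $\sigma_Q$. Put $k_j=M\cdot\Theta_j$. Then $k_j\ge0$ and $\sum m_jk_j=k$. Set
\[
V_Q=\sum_{i\ge1}v_i\Theta_i,\qquad v_i=\frac1k\sum_{j\ge1}c_{ij}k_j.
\]
This divisor is Galois invariant, so it is defined on $\YYY$. The divisor $\frac1kM-\sigma_Q+V_Q$ has degree $0$ on $\Theta_1,\dots,\Theta_s$ and on the whole fiber, hence also on $\Theta_0$. The matrix $(c_{ij})$ is positive definite, so
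\[
c_{ij}\le\sqrt{c_{ii}c_{jj}}\le\gamma(F)\,m_im_j.
\]
Therefore $v_i\le\gamma(F)\,m_i$.
\end{proof}

\subsection{Heights}\label{ss:height}
For $P\in E(\KK)$ there is a unique flat class $\Phi_P\in\Pic(\YYY)_\QQ$ that equals $\sigma_P-\sigma_0$ on the generic fiber and satisfies $\sigma_0^*\Phi_P=0$. Existence follows from Lemma~\ref{lem:V}, and uniqueness from Zariski's lemma. By uniqueness $\Phi_P$ is additive in $P$, so it is defined for all $P\in E(\KK)\otimes\QQ$. Following \cite{Sh}, put
\[
\langle P,Q\rangle_S:=-\pi_*(\Phi_P\cdot\Phi_Q)\in\Pic(S)_\QQ.
\]
We have $\pi_*(\Phi_P\cdot V)=0$ for every vertical divisor $V$. Hence
\begin{equation}\label{eq:height}
\sigma_Q^*\Phi_P=-\langle P,Q\rangle_S\qquad\text{for } Q\in E(\KK).
\end{equation}

Let $C\to S^\circ$ be a smooth complete curve that is not mapped into the discriminant. Then $-\langle P,P\rangle_S\cdot C$ is the self-intersection number of $\Phi_P$ on the integral surface $\YYY\times_{S^\circ}C$. Since $\Phi_P$ has degree $0$ on the fibers, the Hodge index theorem gives
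\begin{equation}\label{eq:pos}
\langle P,P\rangle_S\cdot C\ge0.
\end{equation}

\section{Rational curves on elliptic fibrations}
Theorem~\ref{thm:main} follows from an inequality which needs no positivity assumption.

\begin{theorem}\label{thm:ineq}
Let $P_1,\dots,P_m\in E(\KK)$ span $E(\KK)\otimes\QQ$. Let $\varphi\in\KK(E)\setminus\KK$ be a rational function that is constant on the general member $C$ of a covering family of rational curves. Then $D_S\cdot C\le-2$ on every adapted model $S$.
\end{theorem}

The bound is attained. Indeed, a rational elliptic surface with a fiber of type $\mathrm{II}^*$ has $\deg D_{\PP^1}=-1$, and it has a pencil of rational bisections.

\begin{proof}
Let $k>0$ be the degree of $\varphi$ on $E$. For $t\in\CC$ the zero divisor of $\varphi-t$ on $E$ is linearly equivalent to $(k-1)(0)+(R)$, where $R\in E(\KK)$ does not depend on $t$. Put $p=R/k\in E(\KK)\otimes\QQ$ and write $p=\sum x_jP_j$ with $x_j\in\QQ$.

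Let $\xi_j$ be the fractional part of $x_j$. Consider the points
\[
Q=\sum_j(\lfloor x_j\rfloor+\epsilon_j)P_j,\qquad\epsilon_j\in\{0,1\},
\]
where the $\epsilon_j$ are independent random variables with means $\xi_j$. Denote the corresponding finite average by $\mathbf E$. Then $\mathbf E\,Q=p$, and therefore
\begin{equation}\label{eq:var}
\mathbf E\,\langle p-Q,Q\rangle_S=-\mathbf E\,\langle p-Q,p-Q\rangle_S=-\sum_j\xi_j(1-\xi_j)\langle P_j,P_j\rangle_S.
\end{equation}
If $m=0$, the only point considered is $Q=0$.

The function $\varphi$ is non-constant on every fiber over a dense open subset of $S$. Hence it is constant on only finitely many vertical prime divisors of $\YYY$. Fix a general $t\in\CC$ and let $M$ be the zero divisor of $\varphi-t$ on $\YYY$. Then $M$ has no vertical components and contains none of the sections $\sigma_Q$.

The fibers of $M\to S^\circ$ are finite outside a closed subset of codimension at least $2$. We remove that subset from $S^\circ$. Because $S$ is adapted, a general $C$ still maps into $S^\circ$, and so it is a complete curve in $\YYY$.

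\begin{slemma}\label{lem:upper}
$(K_\YYY+\frac1kM)\cdot C\le-2$.
\end{slemma}
\begin{proof}
The scheme $M$ is Cohen--Macaulay and finite over the smooth variety $S^\circ$. Hence it is flat of degree $k$. For a closed point $y\in M$ with image $s$, the ideal $\mathfrak m_s\OOO_{M,y}$ is generated by a system of parameters. Thus
\[
\mult_yM\le\operatorname{length}\bigl(\OOO_{M,y}/\mathfrak m_s\OOO_{M,y}\bigr)\le k.
\]
By Lemma~\ref{lem:can} the pair $(\YYY,\frac1kM)$ is canonical.

Let $\tilde\YYY\to\YYY$ be a resolution of the indeterminacies of $\varphi$, and let $\tilde M$ be the proper transform of $M$. A general $C$ lifts to a fiber of $\varphi:\tilde\YYY\to\PP^1$ other than $\varphi^{-1}(t)$. So $\tilde M\cdot C=0$. Applying \eqref{eq:free} to a smooth compactification of $\tilde\YYY$, we get
\[
(K_\YYY+\tfrac1kM)\cdot C\le(K_{\tilde\YYY}+\tfrac1k\tilde M)\cdot C=K_{\tilde\YYY}\cdot C\le-2.\qedhere
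\]
\end{proof}

\begin{slemma}\label{lem:lower}
$\frac1kM\cdot C\ge\bigl(L_S-\Gamma_S-\frac14\sum_j\langle P_j,P_j\rangle_S\bigr)\cdot C$.
\end{slemma}
\begin{proof}
For each of our points $Q$ take $V_Q$ from Lemma~\ref{lem:V}. The flat classes $\frac1kM-\sigma_Q+V_Q$ and $\Phi_{p-Q}$ agree on the generic fiber. Hence
\[
\tfrac1kM\sim_\QQ\sigma_Q-V_Q+\Phi_{p-Q}+\pi^*N_Q
\]
for some $N_Q\in\Pic(S)_\QQ$. Restrict this relation to $\sigma_Q$. By \eqref{eq:K} and \eqref{eq:height},
\[
N_Q=L_S+\tfrac1k\sigma_Q^*M+\langle p-Q,Q\rangle_S.
\]
The divisors $\sigma_Q$, $\pi^*\Gamma_S-V_Q$ and $\sigma_Q^*M$ are effective, so they have non-negative degree on $C$. Therefore
\[
\tfrac1kM\cdot C\ge(L_S-\Gamma_S)\cdot C+\Phi_{p-Q}\cdot C+\langle p-Q,Q\rangle_S\cdot C.
\]
Now average over $Q$. The middle term disappears because $\mathbf E\,Q=p$. By \eqref{eq:var}, \eqref{eq:pos} and the inequality $\xi_j(1-\xi_j)\le\frac14$, the average of the last term is at least $-\frac14\sum_j\langle P_j,P_j\rangle_S\cdot C$.
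\end{proof}

The two lemmas and \eqref{eq:K} give $D_S\cdot C\le-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f:Y\dashrightarrow Z$ have uniruled general fiber. Choose a covering family of rational curves contracted by $f$, and an adapted model $S$. By hypothesis $D_S\cdot C\ge0$. Every function in $f^*\CC(Z)$ is constant on $C$, so it belongs to $\KK$ by Theorem~\ref{thm:ineq}. Thus $f$ factors through $S$.

In particular, a general fiber of $f$ contains a curve of genus one, so it is not a rational curve. Hence $Y$ is not birational to a conic bundle.
\end{proof}

\section{Weierstrass models}
\subsection{Change of the base}
Let $W\to S$ satisfy $(*)$ and let $\Delta\in|12L|$ be its discriminant. Since $W$ is regular in codimension $2$, its equation is minimal, and the singular fibers in codimension one are of type $\mathrm I_1$ or $\mathrm{II}$. Thus $L_S=L$, $\Gamma_S=0$, and the coefficients of $\Delta$ are at most $2$.

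\begin{slemma}\label{lem:models}
Let $f:S'\to S$ be a birational morphism with $S'$ smooth and projective. Then the classes
\[
K_{S'}+2L_{S'}-\Gamma_{S'}-f^*(K_S+2L),\qquad K_{S'}+3L_{S'}-f^*(K_S+3L)
\]
are represented by effective $f$-exceptional $\QQ$-divisors.
\end{slemma}
\begin{proof}
Write $K_{S'}=f^*K_S+\sum a_FF$ and $L_{S'}=f^*L-\sum e_FF$, where $F$ runs over the exceptional divisors. Here $e_F\ge0$ and
\[
\ord_Ff^*\Delta=12e_F+d(F).
\]
The pair $(S,\frac14\Delta)$ is canonical by Lemma~\ref{lem:can}. Using \eqref{eq:gamma}, we obtain
\[
a_F\ge\tfrac14\ord_Ff^*\Delta\ge3e_F+\gamma(F).
\]
This proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:W}\textup{(i)}]
Take $m=0$. By Lemma~\ref{lem:models}, $D_{S'}$ is pseudo-effective on every model $S'$ dominating $S$. The divisors $D_{S'}$ are compatible with push-forward, so they are pseudo-effective on all models. Theorem~\ref{thm:main} applies.
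\end{proof}

\begin{sexample}
Let $S\to U$ be a $\PP^1$-bundle and let $L$ have degree $1$ on its fibers. Contracting the zero section of $W$ to $U$ gives a fibration $X\to U$ into del Pezzo surfaces of degree $1$. Their anticanonical base points form a section $\Sigma\simeq U$. By \eqref{eq:K}, $K_S+2L$ is the pull-back of $K_X|_\Sigma$. So, under $(*)$, the variety $X$ is not rational whenever $K_X|_\Sigma$ is pseudo-effective. The dimension of $U$ is arbitrary.
\end{sexample}

\subsection{Optimality}
The example below is isotrivial. We compute its Mordell--Weil group through the irregularity of a cyclic cover, as in \cite{CL}.

\begin{proof}[Proof of Theorem~\ref{thm:W}\textup{(ii)}]
Take general sections $\ell\in H^0(L)$ and $u,v\in H^0(3L)$. Let $W$ be given by
\[
y^2=x^3+B,\qquad B=u^2+\ell^3v.
\]
By Bertini's theorem the divisor $\{B=0\}$ is smooth outside $Z=\{u=\ell=0\}$. It has multiplicity $2$ along $Z$. Hence the discriminant $\{B^2=0\}$ has multiplicity at most $4$, and $W$ is singular only along $\{x=y=u=\ell=0\}$, which has codimension $3$.

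We claim that $E(\KK)=0$. Let $\tilde S$ be an equivariant resolution of the cyclic cover $z^6=B$, and let $E_0$ be the curve $y^2=x^3+1$. A non-zero point $(x,y)\in E(\KK)$ gives a $\mu_6$-equivariant map
\[
(x/z^2,\,y/z^3):\tilde S\dashrightarrow E_0.
\]
It is non-constant, because $\mu_6$ fixes only the origin of $E_0$. The point remains non-zero over a general complete intersection surface, so for this claim we may assume $\dim S=2$. The pull-back of $H^1(E_0,\OOO)$ is then a non-zero subspace of $H^1(\tilde S,\OOO)$ on which $\mu_6$ acts by a non-trivial character.

By the formula for cyclic covers \cite[\S3]{EV}, the non-trivial eigenspaces are dual to
\[
H^1\bigl(S,\OOO(K_S+jL)\otimes\mathscr J(\tfrac j6\{B=0\})\bigr),\qquad1\le j\le5,
\]
where $\mathscr J$ is the multiplier ideal. The singularities of the curve $\{B=0\}$ are ordinary cusps at the points of $Z$. Thus $\mathscr J=\OOO_S$ for $j\le4$, and $\mathscr J=\mathscr I_Z$ for $j=5$. All five groups vanish, by Kodaira's theorem and the Koszul sequence
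\[
0\to\OOO(K_S+L)\to\OOO(K_S+2L)\oplus\OOO(K_S+4L)\to\mathscr I_Z(K_S+5L)\to0.
\]
This contradiction proves the claim. So $W$ satisfies $(*)$.

Now consider the rational function $\varphi=(y-u)/\ell^3\notin\KK$. Its general fiber $\{\varphi=t\}$ is birational to the triple cover
\[
(x/\ell)^3=2tu+t^2\ell^3-v
\]
of $S$. This cover is smooth, and its canonical class is the pull-back of $K_S+2L$. That class is not pseudo-effective, so the fiber is uniruled.
\end{proof}

\section{Fano varieties of large index}
\subsection{The elliptic model}
Let $X$ be as in Theorem~\ref{thm:Fano}. Such varieties exist: take $A=0$ and $B=\sum t_i^{6a}$. Let $W\to\PP^{n-1}$ be the Weierstrass fibration with the same equation and $L=\OOO(a)$. Then $X\setminus\{o\}$ is the complement of the zero section in $W$, so $W$ is smooth.

\begin{proof}[Proof of Theorem~\ref{thm:Fano}]
The point $o$ is a quotient singularity of type $\frac1a(1,\dots,1)$. It is terminal because $n>a$, and it is Gorenstein if $n=2a$. The affine cone over $X$ is a hypersurface of dimension at least $4$ with an isolated singularity, so it is factorial \cite[XI, 3.14]{SGA}. Hence $\Cl(X)$ is generated by $H=\OOO_X(1)$, and adjunction gives $-K_X=(n-a)H$. Restricting to the generic fiber, we see that $E(\KK)=\Pic(E\setminus\{0\})=0$.

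Since $W$ is smooth, its discriminant is smooth at every point with a nodal fiber. At a point with a cuspidal fiber we have $\mult B=1$, so the discriminant has multiplicity $2$. Thus $(*)$ holds. Finally, $K_{\PP^{n-1}}+2L$ has degree $2a-n=n-2r\ge0$. So (i) follows from Theorem~\ref{thm:W}(i).

Let $g:X\dashrightarrow X'$ be a birational map, and use primes for the data of $X'$. The preimage in $W'$ of a general hyperplane is smooth, and its canonical class is the pull-back of $\OOO(1-r')$. It is uniruled because $r'\ge2$. By (i), $g^*$ takes the ratio of two general linear forms into $\KK$. Such ratios generate $\KK'$, so $g^*\KK'\subset\KK$. By symmetry $g^*\KK'=\KK$.

Thus $g$ covers a birational self-map $\psi$ of $\PP^{n-1}$ and identifies the generic fibers. It preserves their origins, which are the only rational points. Choose a smooth projective $S'$ with birational morphisms $f,f':S'\to\PP^{n-1}$ such that $f'=\psi\circ f$. The class $L_{S'}$ depends only on the generic fiber. By Lemma~\ref{lem:models}, the movable part of $|K_{S'}+3L_{S'}|$ is equal both to
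\[
f^*|\OOO(3a-n)|\qquad\text{and to}\qquad f'^*|\OOO(3a'-n)|.
\]
The degrees $3a-n$ and $3a'-n$ are positive. Hence $\psi$ is an isomorphism and $a=a'$.

After a linear change of coordinates we may assume $\psi=\mathrm{id}$. Then $g$ has the form $(x,y)\mapsto(\lambda^2x,\lambda^3y)$ with $\lambda\in\KK^*$, $A'=\lambda^4A$ and $B'=\lambda^6B$. Both equations are minimal, so $\lambda$ has no zeros or poles. Therefore $\lambda\in\CC^*$ and $g$ is an isomorphism.
\end{proof}

\begin{sremark}\label{rem:sing}
Assertions (i) and (ii) hold, with the same proof, whenever $W$ satisfies $(*)$. The preimage of a general hyperplane may then be singular. It is still normal and Gorenstein, and its canonical class is not pseudo-effective, so it is still uniruled.
\end{sremark}

\section{Threefolds}
\subsection{Singular points}
Let $W\to S$ be as in Corollary~\ref{cor:3}. We first check $(*)$. Near the node of a nodal fiber, $W$ has an analytic equation $uv=\delta$, where $\delta$ is a local equation of $\Delta$. This is a smooth point or a point of type $\mathrm{cA}_{j-1}$ with $j=\mult\delta$. So $\mult\delta\le4$.

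At the cusp of a cuspidal fiber, $W$ is smooth or of type $\mathrm{cA}$ only if $\mult A=1$ or $\mult B\le2$. In these cases $\mult(4A^3+27B^2)\le4$. Thus $(*)$ holds.

\begin{proof}[Proof of Corollary~\ref{cor:3}]
Suppose that $W$ is rational. Then $S$ is rational, and $K_S+2L\equiv K_S+\frac16\Delta$ is not pseudo-effective by Theorem~\ref{thm:W}(i). The pair $(S,\frac16\Delta)$ is klt. Run its minimal model program.

Let $R\simeq\PP^1$ be a contracted curve with $R^2=-e<0$. The coefficients of $\Delta$ are at most $2$, so $\Delta\cdot R\ge-2e$ and
\[
0>(K_S+\tfrac16\Delta)\cdot R\ge e-2-\tfrac13e.
\]
Hence $e\le2$ and $12L\cdot R\ge-4$, which forces $L\cdot R\ge0$. Since $e-2+2L\cdot R<0$, we get $e=1$ and $L\cdot R=0$. So the surface stays smooth, and $L$, $A$ and $B$ descend. The program therefore ends with a $\PP^1$-bundle over $\PP^1$ or with $\PP^2$.

In the first case $L$ has degree $0$ on the ruling, so $L$, $A$ and $B$ come from $\PP^1$. Then $W$ is birational to $T\times\PP^1$, where $T$ is a smooth elliptic surface with irreducible fibers and finite Mordell--Weil group. By the Shioda--Tate formula its Picard number is $2$, while $K_T^2=0$. So $T$ is not rational. But $T$ is unirational, which contradicts Castelnuovo's theorem.

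In the second case $\deg L\le1$. If $\deg L=0$, then $W$ dominates an elliptic curve, which is impossible. Hence $L=\OOO(1)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun, T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem{CKPZ} L.~F.~Cavenaghi, L.~Katzarkov, D.~Pomerleano, Z.~Zhang, \emph{An atomic approach to Shokurov's conic-bundle conjecture}, arXiv:2610.41174.
\bibitem{CS} N.~Chen, D.~Stapleton, \emph{Higher index Fano varieties with finitely many birational automorphisms}, arXiv:2110.09568.
\bibitem{CL} J.~I.~Cogolludo-Agust\'in, A.~Libgober, \emph{Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves}, J. Reine Angew. Math. 697 (2014).
\bibitem{CSl} J.~H.~Conway, N.~J.~A.~Sloane, \emph{Sphere packings, lattices and groups}, 3rd ed., Springer, 1999.
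\bibitem{EV} H.~Esnault, E.~Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.
\bibitem{Gr1} M.~M.~Grinenko, \emph{Birational properties of pencils of del Pezzo surfaces of degrees 1 and 2}, Sb. Math. 191 (2000).
\bibitem{Gr2} M.~M.~Grinenko, \emph{Mori structures on a Fano threefold of index 2 and degree 1}, Proc. Steklov Inst. Math. 246 (2004).
\bibitem{SGA} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.
\bibitem{Ko95} J.~Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. 8 (1995).
\bibitem{KoRC} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{Ko97} J.~Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. 62, Part 1, 1997.
\bibitem{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
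\bibitem{KOPP} I.~Krylov, T.~Okada, E.~Paemurru, J.~Park, \emph{$2n^2$-inequality for $cA_1$ points and applications to birational rigidity}, Compos. Math. 160 (2024).
\bibitem{Ma} Yu.~I.~Manin, \emph{Rational surfaces over perfect fields}, Publ. Math. IH\'ES 30 (1966).
\bibitem{P1} Yu.~Prokhorov, \emph{Rationality of Fano threefolds with terminal Gorenstein singularities, I}, Proc. Steklov Inst. Math. 307 (2019).
\bibitem{PV} Yu.~Prokhorov, \emph{Double Veronese cones with singularities}, arXiv:2605.11932.
\bibitem{Pu1} A.~V.~Pukhlikov, \emph{Birational automorphisms of algebraic threefolds with a pencil of del Pezzo surfaces}, Izv. Math. 62 (1998).
\bibitem{Pu2} A.~V.~Pukhlikov, \emph{Birational geometry of Fano hypersurfaces of index two}, Math. Ann. 366 (2016).
\bibitem{Sar} V.~G.~Sarkisov, \emph{On conic bundle structures}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
\bibitem{Sh} T.~Shioda, \emph{On the Mordell--Weil lattices}, Comment. Math. Univ. St. Pauli 39 (1990).
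\bibitem{Si} J.~H.~Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Springer, 1994.
\end{thebibliography}
\end{document}
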